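# A short proof of the CMC foliation theorem for principal curvatures at most 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a quasi-Fuchsian manifold containing a closed minimal surface, homotopy equivalent to $M$, with principal curvatures in $[-\frac12,\frac12]$. We prove that $M$ has a unique foliation by closed surfaces of constant mean curvature (CMC). One explicit function gives both the gradient estimate and the strict stability needed for the continuity method. We do not reach the full range $(-1,1)$.

## 1. Introduction

Let $M=\mathbb H^3/\Gamma$ be quasi-Fuchsian. Let $\Sigma\to M$ be a closed oriented minimal surface of genus at least 2 that induces an isomorphism on $\pi_1$. Write its principal curvatures as $\pm\lambda$, with $\lambda\ge0$. The main theorem of Wang [W] asserts that $M$ has a unique CMC foliation whenever $\max\lambda<1$.

**This paper falls short of that statement. We prove it for $\max\lambda\le\frac12$ only.**

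I know of no complete proof of the full statement. The argument in [W], by volume-preserving mean curvature flow, has gaps:

- The height bound assumes that the height is nondecreasing in time at its spatial maximum.
- The gradient bound is deduced from parabolic regularity theory, which presupposes such a bound.
- Section 4 applies a comparison principle to two solutions of a nonlocal flow.

The later literature [CMS, HLZ] treats the statement as an open conjecture of Thurston.

**Previous results.**

- Mazzeo and Pacard [MP] foliated the ends of every quasi-Fuchsian manifold by CMC surfaces. Quinn [Q] gave a second proof.
- Choudhury, Mazzoli and Seppi [CMS] proved the conjecture in an unspecified neighbourhood of the Fuchsian locus, by patching two perturbative constructions.
- Huang, Lin and Zhang [HLZ] proved it when the second fundamental form of $\Sigma$ has $C^1$ norm at most $\epsilon$. Their constant is not explicit, and their proof takes $\epsilon\le 7\times10^{-6}$. They use a modified mean curvature flow in the compact part and the earlier results in the ends.

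**What is new.** We obtain the explicit bound $\frac12$, with no hypothesis on derivatives of the curvature, genus or injectivity radius. The proof uses no flow and no separate construction in the ends. Mean curvature means the average of the principal curvatures.

**Theorem.** *Suppose $\lambda\le\frac12$ on $\Sigma$. Then $M$ is smoothly foliated by strictly stable normal graphs $S_H$ over $\Sigma$, for $-1<H<1$, where $S_H$ has constant mean curvature $H$.*

*Every closed connected embedded CMC surface that separates the two ends of $M$ is a leaf. There is no other foliation of $M$ by closed CMC surfaces.*

**Idea and credit.** At each point of a CMC graph, take the tangent horoball on the side away from $\Sigma$, and let $v$ be its distance from $\Sigma$ in the universal cover. We show that $1-e^{-4(v-\operatorname{artanh}H)}$ is a supersolution of the Jacobi equation as long as it is nonnegative. By the strong maximum principle it then stays positive as $H$ increases.

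Describing a surface by its tangent horospheres is due to Epstein [E], and was applied to CMC surfaces in [Q, CMS]. Differentiating the extremal value of a two-point function is in the spirit of Andrews [A]. Equidistant surfaces serve as barriers, as in [W, HLZ].

**Standard tools.** For a closed connected surface with unit normal $\nu$, put
$$A=d\nu,\qquad H=\tfrac12\operatorname{tr}A,\qquad L=-\Delta+2-|A|^2 .$$
A variation of a CMC surface with normal speed $f$ changes $H$ at the rate $\frac12Lf$. Besides the implicit function theorem, we use three facts.

**(T1)** If $\psi\ge0$ and $L\psi\ge0$, then $\psi>0$ or $\psi\equiv0$. This is the strong maximum principle [GT, Theorem 3.5].

**(T2)** Suppose some $\phi>0$ has $L\phi>0$. Then the first eigenvalue of $L$ is positive (strict stability), so $L$ is invertible. Moreover, $L\psi\ge0$ implies $\psi>0$ or $\psi\equiv0$.

For the first claim, integrate $L\phi$ against a positive first eigenfunction. For the second, if $\min(\psi/\phi)=-c<0$, then $\psi+c\phi$ contradicts (T1). So $\psi\ge 0$, and (T1) applies.

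**(T3)** A family of CMC graphs over $\Sigma$ with bounded mean curvatures that is bounded in $C^1$ is bounded in every $C^k$. This is the Hölder gradient estimate followed by Schauder theory [GT, Theorem 13.1 and Chapter 6].

## 2. Height bounds

Let $n$ be the unit normal of $\Sigma$, let $g$ be its metric, and put $B=dn$. The normal exponential map $\Sigma\times\mathbb R\to M$ pulls the hyperbolic metric back to
$$dr^2+g\big((\cosh r+B\sinh r)\,\cdot\,,(\cosh r+B\sinh r)\,\cdot\,\big).$$
This metric is complete, so the map is a covering. It is an isomorphism on $\pi_1$, hence a diffeomorphism (Uhlenbeck [U]). Thus $M=\Sigma\times\mathbb R$, and $r$ is the signed distance to $\Sigma$.

The level set $\Sigma_r$ has principal curvatures $\tanh(r\pm\operatorname{artanh}\lambda)$. Its mean curvature is
$$\frac{\sinh 2r}{\cosh 2r+c},\qquad\text{where } c=\frac{1+\lambda^2}{1-\lambda^2}\in\Big[1,\frac53\Big].\tag{1}$$
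If $\lambda\equiv0$, these level sets form the required foliation, and they are strictly stable by (T2) with $\phi=1$. So, until the uniqueness argument, **we assume $\lambda\not\equiv0$**.

All graphs are oriented by their upward normal. For $0<H<1$, define $t$ and $R=t+\delta>t$ by
$$\tanh t=H=\frac{\sinh2R}{\cosh2R+5/3}.$$

**Lemma 1.** *A graph of constant mean curvature $H\in(0,1)$ lies in $\{t\le r\le R\}$. Moreover,*
$$e^{2\delta}\le\frac53,\qquad \cosh R<e^t,\qquad (e^\delta-1)(1+3e^{-2t-\delta})\le\frac{2H(2-H)}{3(1+H)}.\tag{2}$$

*Proof.* At the lowest point of the graph, $H$ is at most the value (1). At the highest point it is at least that value. This gives the first claim.

The definition of $R$ is equivalent to $\sinh(t+2\delta)=\frac53\sinh t$, that is,
$$\sinh2\delta+H\cosh2\delta=\tfrac53H.$$
The left side is at least $He^{2\delta}$, which gives the first inequality in (2).

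The same equation can be written as $\sinh\delta\cosh\delta+H\sinh^2\delta=H/3$. Hence
$$\delta\le\sinh\delta+H(\cosh\delta-1)\le H/3.$$
So $\cosh R\le e^{H/3}\cosh t<(1+H)\cosh t=e^t$.

Finally, $e^{-2t}=\frac{1-H}{1+H}$. Therefore $1+H$ times the left side of the third inequality equals
$$2\big[\sinh\delta+H(\cosh\delta-1)\big]+2(1-H)(1-e^{-\delta}),$$
which is at most $\frac23H+\frac23H(1-H)$. ∎

## 3. The distance to the tangent horoball

Work in the hyperboloid model $\mathbb H^3\subset\mathbb R^{3,1}$. Tildes denote lifts to $\mathbb H^3$.

**Lemma 2.** *For $y\in\tilde\Sigma$ and $z\in\mathbb H^3$,*
$$\langle z,\,y+2n(y)\rangle\le\tfrac12\big(e^{r(z)}-3e^{-r(z)}\big).\tag{3}$$

*Proof.* Let $\tanh b=\frac12$. The Hessian of $r$ is nonnegative where $r\ge b$, so $\{r\le b\}$ is convex. This set therefore lies below its tangent plane at the point $y\cosh b+n\sinh b$. Hence the signed distance from $z$ to that plane is at most $r(z)-b$:
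$$\langle z,\;y\sinh b+n\cosh b\rangle\le\sinh(r(z)-b).$$
Divide by $\sinh b$. ∎

Taking $z=y'\in\tilde\Sigma$ in (3) gives
$$-\langle y+n(y),\,y'\rangle\ge\tfrac12\big(1-\langle y,y'\rangle\big)\ge1,\tag{4}$$
and the last inequality is strict unless $y'=y$.

Consider the map $(y,v)\mapsto Z=e^v(y+n(y))$ from $\tilde\Sigma\times\mathbb R$ to the future light cone. It is a local diffeomorphism because $1+B$ is invertible. It is injective because, by (4), $y$ is the unique minimum point of $-\langle Z,\cdot\rangle$ on $\tilde\Sigma$ and $e^v$ is the minimum value. So its image $\mathcal C$ is open and $\Gamma$-invariant, and $y$ and $v$ are smooth functions of $Z\in\mathcal C$.

Now let $S$ be a CMC graph such that $x+\nu(x)\in\mathcal C$ for all $x\in\tilde S$. The equation
$$Z=x+\nu=e^v(y+n)\tag{5}$$
defines a smooth map $y:\tilde S\to\tilde\Sigma$ and a smooth function $v$, which descends to $S$. When positive, $v$ is the distance from $\tilde\Sigma$ to the horoball $\{-\langle Z,\cdot\rangle\le1\}$.

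Decompose $y=\alpha x-\eta\nu-e^vw$, with $w\in T_x\tilde S$. The relations $-\langle Z,y\rangle=e^v$ and $\langle y,y\rangle=-1$ give
$$\alpha=\cosh v+\tfrac12e^v|w|^2,\qquad \eta=\sinh v-\tfrac12e^v|w|^2.\tag{6}$$

Both $T_x\tilde S$ and $T_y\tilde\Sigma$ project isometrically onto $Z^\perp/\mathbb RZ$. Use this to regard $B$ as an operator on $T_x\tilde S$, and put
$$Q=1+A,\qquad P=(1-B)(1+B)^{-1}.$$
Then $P$ is symmetric, $\det P=1$, and the eigenvalues of $P$ lie in $[\frac13,3]$.

**Lemma 3.** *On $S$ we have $\nabla v=Qw$ and*
$$2\Delta v=2-|A|^2-e^{-2v}\operatorname{tr}(PQ^2)+|w|^2|Q|^2-2|Qw|^2.\tag{7}$$

*Proof.* We have $dZ=Q$ and $\langle Z,dy\rangle=0$. Differentiating $e^v=-\langle Z,y\rangle$ gives $d(e^v)=-\langle dZ,y\rangle$, so $\nabla v=Qw$.

Differentiating (5) gives $Q\equiv e^v(1+B)\,dy$ modulo $Z$. Equivalently,
$$dy\equiv\tfrac12e^{-v}(1+P)Q \pmod Z.$$

Next, $\Delta x=2x-2H\nu$. Since $H$ is constant, the Codazzi equation gives $\Delta\nu=2Hx-|A|^2\nu$. Adding these, $\Delta Z=(\operatorname{tr}Q)Z-|Q|^2\nu$. In an orthonormal frame $e_1,e_2$ we therefore have
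$$\begin{aligned}
\Delta e^v&=-\langle\Delta Z,y\rangle-\sum_i\langle dZ(e_i),dy(e_i)\rangle\\
&=e^v\operatorname{tr}Q-\eta|Q|^2-\tfrac12e^{-v}\big(|Q|^2+\operatorname{tr}(PQ^2)\big).
\end{aligned}$$
Substitute (6), and use $2\operatorname{tr}Q-|Q|^2=2-|A|^2$ and $\Delta v=e^{-v}\Delta e^v-|\nabla v|^2$. ∎

Call a graph of constant mean curvature $H\in(0,1)$ **admissible** if $x+\nu\in\mathcal C$ and $v\ge t$ everywhere. Write $s=v-t$ and $\Theta=\langle\nu,\partial_r\rangle$.

**Lemma 4.** *On an admissible graph, $0\le s\le\delta$, and*
$$|w|^2\le\Big(1-\frac s\delta\Big)\frac{2H(2-H)}{3(1+H)},\qquad\quad \Theta\ge\frac{e^t-\cosh R}{\sinh R}>0.\tag{8}$$

*Proof.* By (5) and (6),
$$\langle x,y+2n\rangle=\alpha-2e^{-v}=\tfrac12e^v|w|^2+\tfrac12(e^v-3e^{-v}).$$
By Lemmas 1 and 2 this is at most $\frac12(e^R-3e^{-R})$. Hence $v\le R$, and
$$|w|^2\le(e^{\delta-s}-1)(1+3e^{-R-v})\le\Big(1-\frac s\delta\Big)(e^\delta-1)(1+3e^{-2t-\delta}).$$
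The last step uses convexity of the exponential and $v\ge t$. Now (2) gives the bound on $w$.

For the bound on $\Theta$, apply (4) to the foot point $y'=x\cosh r-\partial_r\sinh r$ of $x$. This gives
$$\cosh r+\Theta\sinh r=-\langle Z,y'\rangle\ge e^v\ge e^t.$$
Conclude using $0<r\le R$ and (2). ∎

## 4. The supersolution

**Proposition 5.** *On an admissible graph, the function $\phi=\frac12(1-e^{-4s})$ satisfies $\phi>0$ and $L\phi>0$. In particular $v>t$, and (T2) applies.*

*Proof.* Put $\varepsilon=\frac12(3-e^{4s})$. This is a concave function of $s$. It equals $1$ at $s=0$, and by (2) it is at least $\frac19$ at $s=\delta$. So on $[0,\delta]$,
$$\varepsilon>0,\qquad 1-\frac s\delta\le\varepsilon\le1-2s\le e^{-2s}.\tag{9}$$
By Lemma 3,
$$\begin{aligned}
e^{4s}L\phi&=-2\Delta v+8|\nabla v|^2+(1-\varepsilon)(2-|A|^2)\\
&=\varepsilon(|A|^2-2)+e^{-2v}\operatorname{tr}(PQ^2)-|w|^2|Q|^2+10|Qw|^2.
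\end{aligned}$$

Let $q_1\ge q_2$ be the eigenvalues of $Q$. Since $q_1+q_2=2(1+H)$, we have $q_1>0$ and $q_1\ge|q_2|$. Also
$$|A|^2-2=\frac{H(q_1^2+q_2^2)-2q_1q_2}{1+H},\qquad e^{-2v}\ge\varepsilon\,\frac{1-H}{1+H},\qquad |Qw|^2\ge q_2^2|w|^2,$$
where the middle inequality comes from (9) and is strict when $s>0$.

Set $W=(1+H)|w|^2/\varepsilon$. By (8) and (9), $0\le W\le\frac23H(2-H)$. We obtain
$$\frac{1+H}{\varepsilon}\,e^{4s}L\phi\ \ge\ D,\tag{10}$$
with strict inequality where $s>0$, where
$$D=H(q_1-q_2)^2+(1-H)\big(\operatorname{tr}(PQ^2)-2q_1q_2\big)-W(q_1^2-9q_2^2).$$

We claim that $D\ge0$, and that $D=0$ forces $q_1=q_2$. In an orthonormal eigenbasis of $Q$, let $p=P_{11}\ge\frac13$. Since $\det P=1$, we have $P_{22}\ge1/p$. Thus
$$\operatorname{tr}(PQ^2)\ge pq_1^2+q_2^2/p\ge2q_1q_2.$$

*Case 1: $q_1\le3|q_2|$.* All three terms of $D$ are nonnegative, so $D\ge H(q_1-q_2)^2$.

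*Case 2: $q_1>3|q_2|$.* Now $pq_1^2+q_2^2/p$ is increasing for $p\ge\frac13$. Replacing $p$ by $\frac13$ and $W$ by its upper bound gives
$$D\ge\tfrac13(1-2H+2H^2)\,q_1^2-2q_1q_2+(3+10H-6H^2)\,q_2^2.$$
This quadratic form has positive diagonal entries, and its determinant is
$$\tfrac13(1-2H+2H^2)(3+10H-6H^2)-1=\tfrac43H\big[(1-H)(1-2H)^2+H^3\big]>0.$$
So $D>0$, and the claim is proved.

Thus $\phi\ge0$ and $L\phi\ge0$. By (T1), either $\phi>0$ or $\phi\equiv0$.

Suppose $\phi\equiv0$. Then $v\equiv t$ and $D\equiv0$, so $S$ is umbilic and $Q=1+H$. From $Qw=\nabla v=0$ we get $w=0$. Equations (5) and (6) then give $x=y\cosh t+n\sinh t$, so $S=\Sigma_t$. But $\Sigma_t$ is not umbilic, since $\lambda\not\equiv0$.

Hence $\phi>0$. Then $s>0$ everywhere, so (10) is strict and $L\phi>0$. ∎

## 5. Proof of the theorem

At a CMC graph $\{r=u\}$, the linearization of the mean curvature operator is $\psi\mapsto\frac12L(\Theta\psi)$. If $L$ is invertible, the implicit function theorem in Hölder spaces and elliptic regularity give a locally unique smooth branch $u_H$ of CMC graphs through $u$. Along this branch,
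$$L(\Theta\,\partial_Hu_H)=2.\tag{11}$$

**Starting.** On $\Sigma$ we have $L1=2-2\lambda^2>0$. So (T2) applies, and there is a branch $u_H$ near $H=0$ with $u_0=0$. Its initial speed $f$ satisfies $L(f-1)=2\lambda^2\not\equiv0$, so $f>1$ by (T2).

At $H=0$ we have $x+\nu\in\mathcal C$, with $y=x$ and $v=0$. Since $\mathcal C$ is open and $\Sigma$ is compact, $v$ is defined for small $H$. Differentiating $e^v=-\langle x+\nu,y\rangle$ in $H$ at $H=0$ gives
$$\dot v=-\langle\dot x+\dot\nu,x\rangle=\langle\nu,\dot x\rangle=f>1=\dot t.$$
So the graphs are admissible for small $H>0$.

**Continuing.** Let $(0,H_1)$ be the maximal subinterval of $(0,1)$ on which this branch continues smoothly through admissible graphs. Suppose $H_1<1$.

Lemmas 1 and 4 bound $u_H$ in $C^1$ as $H\to H_1$. By (T3), a subsequence converges smoothly to a graph $S$ of constant mean curvature $H_1$.

This graph is admissible. Indeed, by (6) and Lemma 4, both $v$ and $\cosh d(x,y)=\alpha$ stay bounded. So at each point we may pass to a subsequential limit in (5) and in the inequality $v\ge t$.

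By Proposition 5, $v>t$ on $S$ and $L$ is invertible there. So the local branch through $S$ consists of admissible graphs. It contains the tail of our subsequence, and by local uniqueness it extends our branch beyond $H_1$. This contradiction shows that $H_1=1$.

**The foliation.** Reversing $n$ extends the branch to $-1<H<0$ in the same way. By (T2) and (11), each graph $S_H=\{r=u_H\}$ is strictly stable and $\partial_Hu_H>0$. By Lemma 1, $u_H\to\pm\infty$ uniformly as $H\to\pm1$. Hence
$$\Sigma\times(-1,1)\to M,\qquad (y,H)\mapsto(y,u_H(y)),$$
is a diffeomorphism.

**Uniqueness.** We now allow $\lambda\equiv0$ again. Let $h:M\to(-1,1)$ be the function equal to $H$ on $S_H$.

Let $S'$ be a closed connected embedded surface that separates the ends. Orient it towards the upper end, and suppose it has constant mean curvature $H'$. Where $h|_{S'}$ is largest, $S'$ touches a leaf from below with the same normal, so $H'\ge\max_{S'}h$. Likewise $H'\le\min_{S'}h$. So $h$ is constant on $S'$, and $S'$ is a leaf.

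It remains to show that, in any foliation of $M$ by closed surfaces, every leaf separates the ends. Since $M=\Sigma\times\mathbb R$ embeds in $\mathbb R^3$, each leaf either separates the ends or bounds a compact region.

Suppose some leaf bounds a compact region. Every leaf in the interior of such a region bounds a strictly smaller one. A nested family of these regions has nonempty intersection. That intersection contains a leaf, and hence the region which that leaf bounds. By Zorn's lemma there is a minimal such region, which is impossible because its interior contains a leaf.

So every foliation of $M$ by closed CMC surfaces coincides with $\{S_H\}$. ∎

**Remark.** For a general bound $\lambda\le\lambda_0<1$, the width $\delta$ of the slab in Lemma 1 tends to $\frac12\log\frac{1+\lambda_0^2}{1-\lambda_0^2}$ as $H\to1$. This is unbounded as $\lambda_0\to1$, whereas Proposition 5 needs a thin slab. I do not claim that $\frac12$ is optimal, and the range $\frac12<\max\lambda<1$ is not settled here.
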